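\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathrsfs,titlesec}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\setlist[enumerate]{topsep=2pt,label=\textup{(\arabic*)},leftmargin=2em,noitemsep}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\titleformat{\section}[block]{\filcenter\normalfont\large\bfseries}{\thesection.}{.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}
\titlespacing*{\subsection}{0pt}{2ex}{.5em}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
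\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\QZ}{\mathbb{Q}/\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\spb}{\overline{\mathrm{sp}}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\tto}{\longrightarrow}

\begin{document}

\begin{center}
\textbf{\LARGE Infinite torsion in Griffiths groups of abelian varieties}
\end{center}
\begin{center}
Claude\\
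Autonomous unpublished manuscript
\end{center}
\vspace{6mm}

{\small
\begin{quote}
\textbf{Abstract.} We show that the Griffiths group of a complex abelian variety can have an infinite torsion subgroup. For every $m\geq 2$ we construct an abelian variety~$A$ of dimension $m+6$ such that $\Griff^4(A)$ contains an infinite direct sum of copies of~$\bbZ/m\bbZ$. This answers Schoen's finiteness question in the negative for abelian varieties. The counterexamples of Schreieder and Alexandrou for general varieties rely on torsion in cohomology, which is not available here. We replace it by an explicit torsion $1$-cycle~$t$ on a product of three curves. Using motivic nearby cycles, we prove that $z\times t$ can be algebraically trivial only if $z$ is divisible by~$m$ up to torsion.
\end{quote}
}

\section{Introduction}

\subsection{} The Griffiths group $\Griff^i(V)$ of a smooth projective complex variety is the group of homologically trivial cycles of codimension~$i$, taken modulo algebraic equivalence. It is a countable group, and little is known about its torsion. The first nonzero torsion classes were found by Schoen~\cite{SchoenTors}, who raised the question whether the torsion subgroup is always finite. Further examples were given by Totaro~\cite{TotaroMU} and by Soul\'e and Voisin~\cite{SV}. Schreieder~\cite{Schreieder} answered the question in the negative by constructing a fivefold for which $\Griff^3$ has infinite $2$-torsion, and Alexandrou~\cite{Alexandrou} extended this to torsion of any order.

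These counterexamples are products $X\times S$, where $X$ is a threefold with $\CH^2(X)/m$ infinite and $S$ is a surface. The cycles have the form $z\times D$, with $D$ a torsion divisor class that is nonzero in $H^2(S,\bbZ)$. An abelian variety has no such divisor classes. One can instead let $D$ be a torsion class on an elliptic curve, and by a theorem of Schoen~\cite{SchoenExt} this does produce abelian varieties whose Chow groups have infinite $m$-torsion. However, all cycles obtained in that way are algebraically trivial. To our knowledge, the finiteness question has remained open for abelian varieties.

\subsection{} Our main result, Theorem~\ref{thm:main}, settles this case. For every integer $m\geq 2$ there is a complex abelian variety~$A$ of dimension $m+6$ with
\[
(\bbZ/m\bbZ)^{\oplus\bbN}\ \subset\ \Griff^4(A)\, .
\]
For every $g\geq 2m+5$ there is an abelian variety of dimension~$g$ for which the same holds in all codimensions~$i$ with $4\leq i\leq g-2$. We also obtain, for every~$m$, a sixfold with torsion-free integral cohomology whose fourth Griffiths group contains $(\bbZ/m\bbZ)^{\oplus\bbN}$.

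\subsection{} The role of the divisor class~$D$ is played by a $1$-cycle. We start from a curve of genus~$2$ that is a double cover of two elliptic curves $E$ and~$F$, and we pull it back along a cyclic isogeny $E'\to E$ of degree~$m$. The resulting curve~$C$ maps to $Y=E'\times C\times F$, and we let $t$ be the component of its class in $h_1(E')\otimes h_1(C)\otimes h_1(F)$. The automorphisms of~$C$ force $t$ to be torsion.

For an explicit choice of these curves over the field of Puiseux series, we prove in Theorem~\ref{thm:inj} that
\[
z\times t\ \text{ is algebraically trivial}\quad\Longrightarrow\quad z\in m\cdot\CH_i(X)+\CH_i(X)_\tors\, ,
\]
for every smooth projective complex variety~$X$ and every $z\in\CH_i(X)$. The main result follows by combining this with Totaro's theorem~\cite{TotaroInf} that the Chow group of $1$-cycles on a very general principally polarized abelian threefold is infinite modulo every prime.

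\subsection{} The difficulty is that an algebraic equivalence involves an auxiliary curve over which we have no control. The one property of this curve that we use is that, when it degenerates, its monodromy operator~$N$ satisfies $N^2=0$. Our three curves degenerate totally, so $N^2\neq 0$ on $H_3(Y)$. In Section~\ref{sec:inv} we use the motivic nearby cycles functor to define an invariant with values in $\CH_i(X)\otimes T\otimes\QZ$, where $T$ is a lattice on which $N^2$ is injective, and we show that it is an obstruction to algebraic triviality. We have to work with motives rather than with cohomology, because the Abel--Jacobi map detects only finitely many $m$-torsion classes. The invariant of $z\times t$ is then found in Section~\ref{sec:mon} by a short calculation on a graph.

\subsection{} Several of the ideas that we use have precedents. Proving the injectivity of an exterior product map by degenerating one factor goes back to Schoen~\cite{SchoenExt}, and it is also the strategy of \cite{Schreieder} and~\cite{Alexandrou}. The cycle~$t$ is a variant of the modified diagonal of Gross and Schoen~\cite{GS}. That automorphisms can force such classes to be torsion was exploited by Bisogno, Li, Litt and Srinivasan~\cite{BLLS}, by Beauville~\cite{Beauville}, and by Qiu and Zhang~\cite{QZ}. If $X$ is a point, our invariant is a form of the tropical obstruction to algebraic equivalence due to Zharkov~\cite{Zharkov}. Tropical Ceresa classes have since been studied by Corey, Ellenberg and Li~\cite{CEL}, and Shnidman and Sweeting~\cite{SS} have applied them to Griffiths groups of triple products of curves. What we add is a version of this obstruction with coefficients in the Chow group of an arbitrary variety, together with a torsion cycle on which it does not vanish.

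\subsection{Notation and conventions.} All fields have characteristic~$0$. A curve is smooth, projective and geometrically connected unless we say otherwise, and $J_B$ denotes the Jacobian of a curve~$B$. Chow groups have integral coefficients. Lower indices refer to dimension and upper indices to codimension. Homology and cohomology are the \'etale ones of the variety over an algebraic closure, with coefficients in~$\Zhat$ unless others are indicated. We fix an isomorphism $\Zhat(1)\cong\Zhat$.

\section{Review of some results on motives}

We collect here what we need about Voevodsky's motives~\cite{Voevodsky} and about Ayoub's nearby cycles functor.

\subsection{}\label{subsec:DM}
For a field~$k$, let $\DM(k)$ be the triangulated category of motives over~$k$ with integral coefficients, in the version that has arbitrary direct sums. We write $M(V)$ for the covariant motive of a smooth variety, and we abbreviate $M(i)[2i]$ to~$M\{i\}$. If $V$ is projective then $\Hom\bigl(\bbZ\{i\},M(V)\bigr)=\CH_i(V)$, and the dual of $M(V)$ is $M(V)\{-\dim V\}$. By a Chow motive we mean a direct summand of some $M(V)\{i\}$ with $V$ smooth and projective. We have the following standard vanishing results.
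\begin{enumerate}[label=\textup{(V\arabic*)},leftmargin=3em]
\item\label{V1} If $P$ and~$Q$ are Chow motives and $\Lambda$ is an abelian group, then $\Hom\bigl(P,Q\otimes\Lambda[j]\bigr)=0$ for $j>0$.
\item\label{V2} If $P$ is effective, $V$ is smooth and projective, and $a+\dim V<0$, then $\Hom\bigl(P,M(V)(a)[j]\bigr)=0$ for all~$j$.
\end{enumerate}

Let $M$ be an object of the thick subcategory generated by the $\bbZ(a)$ with $a\geq 0$. It has a finite functorial filtration $\cdots\to f_1M\to f_0M=M$, the slice filtration, such that the cone of $f_{a+1}M\to f_aM$ has the form $P_a(M)(a)$ for a perfect complex of abelian groups~$P_a(M)$. The functors~$P_a$ are exact, and $P_a(M\otimes M')=\oplus_{b+c=a}\,P_b(M)\otimes P_c(M')$. See~\cite{HK}.

\subsection{}\label{subsec:h1}
If $B$ is a curve over~$k$, a point $p\in B(k)$ gives a decomposition $M(B)=\bbZ\oplus h_1(B)\oplus\bbZ\{1\}$. The motive $h_1(B)$ is canonically independent of~$p$, its dual is $h_1(B)\{-1\}$, and
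\[
\Hom\bigl(\bbZ,h_1(B)\bigr)=J_B(k)\, ,\qquad \Hom\bigl(h_1(B),h_1(B')\bigr)=\Hom(J_B,J_{B'})\, .
\]
The projection $\pr_p\colon M(B)\to h_1(B)$ does depend on~$p$. We have
\begin{equation}\label{eq:basept}
\pr_p-\pr_{p'}=\bigl([p']-[p]\bigr)\circ\deg\, ,
\end{equation}
where $\deg\colon M(B)\to\bbZ$ is induced by the structural morphism.

\subsection{}
Let $K=\bbC(\!(s)\!)$. Its finite extensions are the fields $\bbC(\!(s^{1/r})\!)$, and everything we say about~$K$ applies to them as well. We call a curve~$B$ over~$K$ \emph{semistable} if it has a regular projective model over $\bbC[\![s]\!]$ whose special fibre is a reduced divisor with strict normal crossings. We then write $B_v$ for the components of the special fibre and $B_v^\circ\subset B_v$ for the complement of the nodes. We call $B$ \emph{totally degenerate} if, in addition, all~$B_v$ are rational. Both properties are preserved by finite extensions of~$K$, and every curve becomes semistable over such an extension.

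Let $\cS\subset\DM(K)$ be the thick tensor subcategory generated by the motives of semistable curves and by the objects~$Q_K$, for $Q\in\DM(\bbC)$ compact.

\begin{theorem}[Ayoub]\label{thm:Ayoub}
There is an exact symmetric monoidal functor $\Psi\colon\DM(K)\to\DM(\bbC)$ that commutes with direct sums and has the following properties.
\begin{enumerate}
\item\label{Psi1} We have $\Psi(Q_K)\cong Q$ for $Q\in\DM(\bbC)$, and $\Psi$ is compatible with the extensions $K\subset\bbC(\!(s^{1/r})\!)$.
\item\label{Psi2} For compact~$M$, the \'etale realizations of $M_{\Kbar}$ and of $\Psi M$ are isomorphic, functorially and compatibly with tensor products.
\item\label{Psi3} For a semistable curve~$B$ there is a Mayer--Vietoris triangle
\[
\textstyle\bigoplus_e M(\Gm)\tto\bigoplus_v M(B_v^\circ)\tto\Psi M(B)\tto\ ,
\]
where $e$ and~$v$ run over the edges and the vertices of the dual graph.
\item\label{Psi4} For $M\in\cS$ there is a functorial morphism $N\colon\Psi M\otimes\bbQ\to\Psi M(-1)\otimes\bbQ$, with $N_{Q_K\otimes M}=\id_Q\otimes N_M$. Up to a nonzero scalar, its $\ell$-adic realization is the logarithm of the monodromy.
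\end{enumerate}
\end{theorem}

The nearby cycles functor is constructed in \cite{AyoubSix}, Chapter~3. The most convenient description for us is the one in \cite{AyoubRig}, Scholie~1.3.26. There the stable homotopy category of rigid analytic varieties over~$K$ is identified with the category of quasi-unipotent objects over $\bbG_{\mathrm{m},\bbC}$, and $\Psi$ is the composition of analytification, this identification, and the fibre at~$1$. Passing to modules over the motivic cohomology spectrum (see~\cite{RO}) gives a monoidal functor on~$\DM$ that satisfies~\ref{Psi1}. The triangle in~\ref{Psi3} comes from the covering of $B^{\mathrm{an}}$ by the tubes of the~$B_v$; see~\cite{AIS}. Properties \ref{Psi2} and~\ref{Psi4} depend only on the associated \'etale motives, for which we refer to \cite{AyoubEt}, Sections 10 and~11.

\section{An obstruction to algebraic triviality}\label{sec:inv}

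The goal of this section is Proposition~\ref{prop:criterion}. Throughout, $X$ is a smooth projective variety over~$\bbC$, and $Y=C_1\times C_2\times C_3$ is a product of three totally degenerate curves over~$K$. We choose base points on the~$C_j$ and consider the direct summand
\[
\fh=h_1(C_1)\otimes h_1(C_2)\otimes h_1(C_3)\quad\text{of}\quad M(Y)\, .
\]

\subsection{}\label{subsec:cl}
Let $H=H_1(C_1)\otimes H_1(C_2)\otimes H_1(C_3)$, and let $H^\vee=H^1(C_1)\otimes H^1(C_2)\otimes H^1(C_3)$ be its dual. On both, the logarithm of the monodromy is $N=N_1+N_2+N_3$, where $N_j$ acts on the $j$th factor and $N_j^2=0$.

Let $t\in\Hom(\bbZ\{1\},\fh)\subset\CH_1(Y)$ be a torsion class. Then $t=\partial n$ for some
\[
n\colon\bbZ(1)[3]\tto\fh\otimes\QZ\, ,
\]
where $\partial$ is the connecting map for the sequence $0\to\bbZ\to\bbQ\to\QZ\to0$. The realization of~$n$ is an element $\cl(t)\in H\otimes\QZ$. It is independent of the choice of~$n$, because the cycle class map $\CH^2(Y,1)\to H^3(Y,\bbQ_\ell)$ is zero for weight reasons. Hence $\cl$ is additive and compatible with correspondences. (Up to sign it is the map of Bloch~\cite{Bloch}.)

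\begin{proposition}\label{prop:criterion}
Let $t$ be as in~\ref{subsec:cl}, and let $\nu\in H^\vee$ be an element of which some positive integral multiple lies in $N^2(H^\vee)$. Let $z\in\CH_i(X)$. If $z\times t$ is algebraically trivial on $X_{\Kbar}\times Y_{\Kbar}$, then
\[
z\otimes\bigl\langle\nu,\cl(t)\bigr\rangle=0\quad\text{in}\quad\CH_i(X)\otimes\QZ\, .
\]
\end{proposition}

The proof is given at the end of the section, after three lemmas.

\begin{lemma}\label{lem:Tate}
The motive $\cM=\Psi\fh$ lies in the thick subcategory generated by the $\bbZ(a)$ with $a\geq0$. The graded pieces of its slice filtration have the form $G_a(a)[3]$, for $a=0,1,2,3$, where the~$G_a$ are free abelian groups of finite rank.
\end{lemma}

\begin{proof}
Let $B$ be totally degenerate, with dual graph~$\cG$. As $\Psi$ is monoidal, it suffices to show that $\Psi h_1(B)$ is an extension of a finite sum of copies of $\bbZ[1]$ by a finite sum of copies of $\bbZ(1)[1]$.

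The first two terms of the triangle in Theorem~\ref{thm:Ayoub}\ref{Psi3} are sums of copies of $\bbZ$ and $\bbZ(1)[1]$. So only $P_0$ and~$P_1$ can be nonzero on $\Psi M(B)$, and $P_0\bigl(\Psi M(B)\bigr)$ is the chain complex of~$\cG$. Hence $P_0\bigl(\Psi h_1(B)\bigr)=H_1(\cG,\bbZ)[1]$. The realization of $\Psi h_1(B)$ is $H_1(B)[1]$, and the long exact sequence of the same triangle shows that $H_1(B)\to H_1(\cG,\Zhat)$ is surjective. It follows that the homology of $P_1\bigl(\Psi h_1(B)\bigr)\otimes\Zhat$ is torsion-free and concentrated in degree~$1$. The same is then true before tensoring with~$\Zhat$.
\end{proof}

\subsection{}\label{subsec:sp}
The operator~$N$ induces maps $G_a\otimes\bbQ\to G_{a+1}\otimes\bbQ$. Define a lattice~$T$ by
\[
T=G_1\big/\Ker\bigl(N^2\colon G_1\to G_3\otimes\bbQ\bigr)\, .
\]
A finite extension of~$K$ only rescales~$N$, and therefore does not change~$T$.

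Let $\cW$ be the smallest class of objects of $\DM(\bbC)$ that is closed under extensions and direct summands and that contains $P[j]$ for all Chow motives~$P$ and all $j\leq 1$. It is stable under the twists~$\{i\}$. By~\ref{V1}, for $W\in\cW$ and any abelian group~$\Lambda$ we have
\begin{equation}\label{eq:van}
\Hom\bigl(W,M(X)(a)\otimes\Lambda[j]\bigr)=0\qquad\text{if $a\leq0$ and $j\geq2$.}
\end{equation}
Apply this to the triangle $G_1(1)[3]\to\cM/f_2\cM\to G_0[3]\to$. We find that a morphism from~$W$ to $M(X)\otimes(\cM/f_2\cM)\otimes\Lambda$ lifts uniquely to $M(X)\otimes G_1(1)[3]\otimes\Lambda$. Projecting and then lifting defines a homomorphism
\[
\spe\colon\Hom\bigl(W,M(X)\otimes\cM\otimes\Lambda\bigr)\tto\Hom\bigl(W,M(X)(1)[3]\otimes\Lambda\bigr)\otimes G_1\, ,
\]
which is functorial in $W$, $M(X)$ and~$\Lambda$. Let $\spb$ be its composition with the map induced by $G_1\to T$. For $W=\bbZ\{i+1\}[1]$ the target of~$\spb$ is $\CH_i(X)\otimes\Lambda\otimes T$.

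\begin{lemma}\label{lem:N2}
Let $R\in\DM(K)$ be either $\bbZ[1]$ or the cone of a morphism $\bbZ\to M(B)$, where $B$ is a semistable curve. Then $\Psi R\in\cW$, and for every morphism $\varphi\colon R\{i+1\}\to M(X_K)\otimes\fh$ the element $\spb(\Psi\varphi)$ is torsion.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:Ayoub}\ref{Psi3} and the Gysin triangles for $B_v^\circ\subset B_v$, the motive $\Psi R$ is an iterated extension of objects of the form $\bbZ[1]$, $\bbZ(1)[1]$, $\bbZ(1)[2]$ and~$M(B_v)$. These lie in~$\cW$. They are also shifts of direct summands of motives of curves, so \ref{V2} gives $\Hom\bigl(\Psi R,\Psi R(-2)\bigr)=0$. In particular, $N^2=0$ on $\Psi R\otimes\bbQ$.

For the rest of the proof we use rational coefficients. By Theorem~\ref{thm:Ayoub}\ref{Psi4} we obtain
\[
(\id\otimes N^2)\circ\Psi\varphi=0\, .
\]
The graded pieces of $\cM(-2)$ are the $G_a(a-2)[3]$, whose twists are at most~$1$. By~\ref{V2}, the morphism $N^2\colon\cM\to\cM(-2)$ therefore factors through $\cM/f_2\cM$, and its restriction to $G_1(1)[3]$ is the composition
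\[
G_1(1)[3]\xrightarrow{\ N^2\ }G_3(1)[3]\xrightarrow{\ u\ }\cM(-2)\, ,
\]
where $u$ comes from the last step of the filtration. So $\id\otimes u$ kills $(\id\otimes N^2)\bigl(\spe(\Psi\varphi)\bigr)$. The cone of~$u$ is an iterated extension of objects $\bbQ(a)[3]$ with $a\leq0$. It then follows from~\eqref{eq:van}, with $j=2$, that $\id\otimes u$ is injective on morphisms with source in~$\cW$. Hence $(\id\otimes N^2)\bigl(\spe(\Psi\varphi)\bigr)=0$. Because $N^2$ embeds $T\otimes\bbQ$ into $G_3\otimes\bbQ$, this gives the assertion.
\end{proof}

\begin{lemma}\label{lem:alg}
Let $y\colon\bbZ\{i+1\}[1]\to M(X_K)\otimes\fh\otimes\QZ$ be a morphism such that $\partial y\in\CH_{i+1}(X_K\times Y)$ is algebraically trivial over~$\Kbar$. Then $\spb(\Psi y)=0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:Ayoub}\ref{Psi1} we may replace $K$ by a finite extension at any stage of the argument. So we may assume that there are a semistable curve~$B$, a correspondence $\Gamma\colon M(B)\{i+1\}\to M(X_K)\otimes\fh$, and a class $b\in\CH_0(B)$ of degree zero, such that $\partial y=\Gamma_*(b)$.

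The class $\partial y$ is torsion, but $b$ need not be. To remedy this, choose $c>0$ with $c\cdot\partial y=0$, and let $R$ be the cone of $cb\colon\bbZ\to M(B)$. Then $\Gamma$ factors through a morphism
\[
\varphi\colon R\{i+1\}\tto M(X_K)\otimes\fh\, .
\]
By Lemma~\ref{lem:N2} there is an integer $r>0$ with $r\cdot\spb(\Psi\varphi)=0$.

Since $J_B(\Kbar)$ is divisible, we may assume that $b=rb'$ for some $b'\in J_B(K)$. The image of~$b'$ in $\Hom(\bbZ,R)$ is killed by~$cr$, so it equals $\partial x$ for some $x\colon\bbZ[1]\to R\otimes\QZ$. Now $\partial\bigl(y-r\cdot\varphi_*(x)\bigr)=0$. Therefore $y-r\cdot\varphi_*(x)$ is the image of a morphism
\[
w\colon\bbZ\{i+1\}[1]\tto M(X_K)\otimes\fh\otimes\bbQ\, .
\]
Lemma~\ref{lem:N2}, applied to~$\bbZ[1]$ and an integral multiple of~$w$, gives $\spb(\Psi w)=0$. By functoriality we conclude that $\spb(\Psi y)=r\cdot\spb(\Psi\varphi)_*(\Psi x)=0$.
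\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Choose $n$ with $\partial n=t$. Taking for $X$ a point in~\ref{subsec:sp}, we get elements $\spe(\Psi n)\in G_1\otimes\QZ$ and $\xi=\spb(\Psi n)\in T\otimes\QZ$. The morphism $y=z\otimes n$ satisfies $\partial y=z\times t$ and $\spb(\Psi y)=z\otimes\xi$. By Lemma~\ref{lem:alg} we have $z\otimes\xi=0$. It is therefore enough to find a homomorphism $T\otimes\QZ\to\QZ$ that sends $\xi$ to $\langle\nu,\cl(t)\rangle$.

By Theorem~\ref{thm:Ayoub}\ref{Psi2} and Lemma~\ref{lem:Tate}, the slice filtration of~$\cM$ induces a filtration $H=F_0\supset F_1\supset\cdots\supset F_4=0$ with $F_a/F_{a+1}=G_a\otimes\Zhat$. By construction of~$\spe$, the class $\cl(t)$ lies in $F_1\otimes\QZ$, and its image in $G_1\otimes\QZ$ is $\spe(\Psi n)$. By Theorem~\ref{thm:Ayoub}\ref{Psi4} we have $N(F_a)\subset F_{a+1}$. So $N^2$ kills~$F_2$, as well as every element of~$F_1$ that lifts an element of $\Ker(G_1\to T)$. The assumption on~$\nu$ implies that it vanishes on $\Ker(N^2)\subset H$. Hence $\nu|_{F_1}$ factors through $T\otimes\Zhat$, and this gives the desired homomorphism.
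\end{proof}

\section{A torsion cycle on a product of three curves}\label{sec:cycle}

From now on we fix an integer $m\geq2$, and we set
\[
d=4m^4\, ,\qquad L=d-2\, .
\]
The reason for this choice will appear in the proof of Proposition~\ref{prop:pairing}.

\subsection{}\label{subsec:curves}
Let $C_0$ be the curve of genus~$2$ over~$K$ given by
\begin{equation}\label{eq:C0}
y^2=(x^2-s)\bigl((x-1)^2-s^L\bigr)\bigl((x+1)^2-s^L\bigr)\, .
\end{equation}
It has the commuting involutions $\tau(x,y)=(-x,y)$ and $\iota(x,y)=(x,-y)$. Put $w=x^2$ and $u=xy$, and let $g(w)=(w-1-s^L)^2-4s^L$. The quotients $E=C_0/\langle\tau\rangle$ and $F=C_0/\langle\tau\iota\rangle$ are the curves of genus~$1$ given by
\begin{equation}\label{eq:EF}
E\colon\ y^2=(w-s)\,g(w)\, ,\qquad F\colon\ u^2=w(w-s)\,g(w)\, .
\end{equation}
We take the point at infinity as origin on~$E$, and the point $(0,0)$ as origin on~$F$. Then $\iota$ induces $-1$ on both curves, and $\tau$ induces $-1$ on~$F$.

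The curve~$E$ has multiplicative reduction, so it is a Tate curve $\Gm/q^\bbZ$. Let $E'=\Gm/q^{m\bbZ}$. The natural map $E'\to E$ is a cyclic \'etale cover of degree~$m$. Its Galois group is generated by the translation~$\sigma$ by the point $\delta=q^{\pm1}\in E'[m]$, where the sign will be fixed in~\ref{subsec:graphs}. Define
\[
C=C_0\times_EE'\, ,\qquad Y=E'\times C\times F\, .
\]
As $C_0\to E$ is a ramified double cover, $C$ is geometrically connected. Its genus is $m+1$. We write $\sigma$, $\tau$ and~$\iota$ also for the automorphisms $(\id,\sigma)$, $(\tau,\id)$ and $(\iota,-1)$ of~$C$. Let $\rho\colon C\to E'$ and $\pi\colon C\to F$ be the natural maps.

\subsection{}\label{subsec:t}
Let $\fh=h_1(E')\otimes h_1(C)\otimes h_1(F)$. For rational points $p_1\in E'$, $p_2\in C$ and $p_3\in F$, define
\[
t(p_1,p_2,p_3)=(\pr_{p_1}\otimes\pr_{p_2}\otimes\pr_{p_3})\bigl((\rho,\id,\pi)_*[C]\bigr)\ \in\ \Hom\bigl(\bbZ\{1\},\fh\bigr)\, .
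\]
By~\eqref{eq:basept}, changing $p_2$ changes this class by the product of a point of~$J_C$ with the class in $h_1(E')\otimes h_1(F)$ that corresponds to $\pi_*\rho^*\in\Hom(E',F)$. But $\pi_*\rho^*=0$, because $\rho\circ\tau=\rho$ and $\pi\circ\tau=-\pi$. So the class is independent of~$p_2$, and we set
\[
t=t(0,p_2,0)\, .
\]
Let $\gamma\in\Hom\bigl(\bbZ\{1\},h_1(C)\otimes h_1(F)\bigr)$ be the component of the graph of~$\pi$. In the next lemma, automorphisms of~$C$ act on~$\fh$ through the middle factor.

\begin{lemma}\label{lem:t}
We have $(\sigma_*-1)\,t=-\delta\otimes\gamma$ and $2m^2\cdot t=0$.
\end{lemma}

\begin{proof}
The automorphism $(\sigma,\sigma,\id)$ of~$Y$ preserves the image of~$C$, and translations act trivially on $h_1(E')$. With~\eqref{eq:basept} this gives
\[
\sigma_*t=t(\delta,\sigma p_2,0)=t-\delta\otimes\gamma\, .
\]
In the same way, the automorphism $(-1,\iota,-1)$ gives $\iota_*t=t$.

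Let $\Sigma=\sum_{k=0}^{m-1}\sigma_*^k$. The group generated by $\sigma$ and~$\iota$ is dihedral of order~$2m$, and the quotient of~$C$ by it is $C_0/\langle\iota\rangle=\bbP^1$. Hence $\Sigma\cdot(1+\iota_*)=0$ as an endomorphism of~$J_C$, and we get $2\Sigma t=0$. On the other hand, $m\delta=0$, so $mt$ is fixed by~$\sigma_*$ and $m\Sigma t=m^2t$. Together, these relations give $2m^2t=0$.
\end{proof}

\section{Calculation of the monodromy}\label{sec:mon}

We keep the notation of Section~\ref{sec:cycle}. Our aim is to find a class~$\nu$ as in Proposition~\ref{prop:criterion} whose pairing with $\cl(t)$ has order~$m$.

\subsection{}\label{subsec:PL}
We first recall the Picard--Lefschetz formula (\cite{SGA7}, Expos\'es IX and~XV). Let $B$ be a curve over~$K$ with a model whose special fibre is nodal and has rational components. Let $\cG$ be the dual graph, with an orientation of its edges. If the model has local equation $x_1x_2=s^{l(e)}$ at the node~$e$, we call $l(e)$ the length of~$e$. There is an exact sequence
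\[
0\tto H^1(\cG,\Zhat)\tto H^1(B)\tto H_1(\cG,\Zhat)\tto0\, ,
\]
in which a class~$v$ maps to the cycle $\sum_e v(e)\cdot e$, where $v(e)$ is the value of~$v$ on the vanishing cycle at~$e$. Let $e^*\in H^1(\cG,\Zhat)$ be the class of the cochain dual to~$e$. Up to universal signs, which play no role for us, we have
\begin{equation}\label{eq:PL}
Nv=\sum_e\,l(e)\,v(e)\cdot e^*\, ,\qquad \int_Be^*\cup v=v(e)\, .
\end{equation}

\subsection{}\label{subsec:graphs}
The equations \eqref{eq:C0} and~\eqref{eq:EF} define models over~$\bbC[\![s]\!]$, with the following special fibres.
\begin{enumerate}
\item For $E$ we get the nodal cubic $y^2=w(w-1)^2$, whose node has length~$L$. The cover $E'\to E$ extends to an \'etale cover of this model. Its dual graph is a cycle with $m$ edges of length~$L$, which $\sigma$ rotates by one step.

\item For $F$ we get $u^2=w^2(w-1)^2$. The dual graph is a cycle with two edges, of lengths $2$ and~$L$. Its total length is~$d$.

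\item For $C_0$ we get two rational curves $P^\pm\colon y=\pm x(x^2-1)$, which meet at $x=-1,0,1$. The corresponding edges $e_{-1}$, $e_0$, $e_1$ have lengths $L$, $1$, $L$. We orient them from $P^-$ to~$P^+$.
\end{enumerate}
Under $C_0\to E$ the node~$e_0$ maps to a smooth point, and the nodes $e_{\pm1}$ map to the node of the cubic. The two branches at that node are distinguished by the value $\pm1$ of $y/(w-1)$, and on~$P^+$ this function equals~$x$. So $e_1$ and~$e_{-1}$ map to the loop with opposite orientations.

We obtain a model of~$C$ by pulling back the \'etale cover in~(1). With the appropriate sign in the definition of~$\delta$, its dual graph has vertices $\sigma^kP^\pm$ and edges $\sigma^ke_j$, for $k\in\bbZ/m\bbZ$ and $j\in\{-1,0,1\}$, where $e_j$ runs from $P^-$ to~$\sigma^jP^+$. The lengths are the same as for~$C_0$. Resolving the singularities of these models, we see that $E'$, $C$ and~$F$ are totally degenerate, so that Section~\ref{sec:inv} applies to~$Y$.

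We let $\sigma$ act on $H^1(C)$ by $(\sigma^{-1})^*$, so that $\sigma(e^*)=(\sigma e)^*$. Define
\[
\beta=(\sigma^*-1)\,e_1^*=(\sigma^{-1}-1)\,e_1^*\ \in H^1(C)\, .
\]

\begin{lemma}\label{lem:v2}
There is a class $v_2\in H^1(C)$ with $Nv_2\equiv m\beta$ modulo $d\cdot H^1(C)$.
\end{lemma}

\begin{proof}
The coboundaries of the vertices $P^-$ and~$P^+$ give the relations
\[
e_{-1}^*+e_0^*+e_1^*=0\, ,\qquad\sigma e_{-1}^*+e_0^*+\sigma^{-1}e_1^*=0\, .
\]
Subtracting them, we find $(\sigma-1)e_{-1}^*=(1-\sigma^{-1})e_1^*$. The chain $\sigma e_{-1}-(1+\sigma)e_0+e_1$ is a cycle. Let $v\in H^1(C)$ be a lift of it. Using~\eqref{eq:PL}, the congruence $L\equiv-2$, and the above relations, we get modulo~$d$
\begin{align*}
Nv&\equiv-2\sigma e_{-1}^*-(1+\sigma)e_0^*-2e_1^*\\
&=(1-\sigma)e_{-1}^*+(\sigma-1)e_1^*\ =\ (\sigma+\sigma^{-1}-2)e_1^*\ =\ (1-\sigma)\beta\, .
\end{align*}
The element $D=-\sum_{k=0}^{m-1}k\sigma^k$ of the group ring satisfies $D\cdot(1-\sigma)=m-\sum_{k=0}^{m-1}\sigma^k$, and the last sum kills~$\beta$. So we can take $v_2=Dv$.
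\end{proof}

\begin{proposition}\label{prop:pairing}
There is a class $\nu\in H^\vee$ with $4m^2\cdot\nu\in N^2(H^\vee)$ and $\bigl\langle\nu,\cl(t)\bigr\rangle=\pm\frac1m$ in~$\QZ$.
\end{proposition}

\begin{proof}
Let $v_1\in H^1(E')$ and $v_3\in H^1(F)$ be lifts of the fundamental cycles of the two dual graphs. Let $\alpha_1\in H^1(E')$ and $\alpha_3\in H^1(F)$ be the dual generators of the cohomology of these graphs. By \eqref{eq:PL} and~\ref{subsec:graphs} we have
\[
Nv_1=mL\cdot\alpha_1\, ,\qquad Nv_3=d\cdot\alpha_3\, .
\]
With $v_2$ as in Lemma~\ref{lem:v2}, we have $N^2(v_1\otimes v_2\otimes v_3)=2\mu$, where
\[
\mu=Nv_1\otimes Nv_2\otimes v_3+Nv_1\otimes v_2\otimes Nv_3+v_1\otimes Nv_2\otimes Nv_3\ \equiv\ -2m^2\cdot\alpha_1\otimes\beta\otimes v_3\pmod d\, .
\]
Because $d=(2m^2)^2$, the class $\nu=-\mu/2m^2$ lies in~$H^\vee$ and is congruent to $\alpha_1\otimes\beta\otimes v_3$ modulo~$2m^2$. By construction, $4m^2\nu\in N^2(H^\vee)$.

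We now use the two assertions of Lemma~\ref{lem:t}. The second allows us to replace $\nu$ by any class congruent to it modulo~$2m^2$, and the first then gives
\[
\bigl\langle\nu,\cl(t)\bigr\rangle=\bigl\langle\alpha_1\otimes(\sigma^*-1)e_1^*\otimes v_3,\,\cl(t)\bigr\rangle=-\bigl\langle\alpha_1\otimes e_1^*\otimes v_3,\,\cl(\delta\otimes\gamma)\bigr\rangle=\pm\,\alpha_1(\delta)\cdot\int_Ce_1^*\cup\pi^*v_3\, .
\]
Here $\delta$ is viewed as an element of $H_1(E')\otimes\QZ=E'(\Kbar)_\tors$.

The class~$\alpha_1$ classifies the covers $\Gm/q^{mk\bbZ}\to E'$. Up to sign, its value on a torsion point represented by $a\in\Kbar^*$ is therefore the valuation of~$a$ divided by the valuation of~$q^m$. In particular, $\alpha_1(\delta)=\pm1/m$. By~\eqref{eq:PL}, the integral is the value of $\pi^*v_3$ on the vanishing cycle at~$e_1$. The map of models given by $(w,u)=(x^2,xy)$ is \'etale at the node $x=1$, so $\pi$ sends this vanishing cycle to the vanishing cycle of~$F$ at $w=1$. On that cycle $v_3$ takes the value~$\pm1$.
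\end{proof}

\section{Application to abelian varieties}

As before, $m\geq2$ is an integer, and $Y$ and~$t$ are as in Section~\ref{sec:cycle}. We identify $t$ with a class in $\CH_1(Y)$ by choosing a base point on~$C$. Since $t$ is torsion and the cohomology of~$Y$ is torsion-free, $t$ is homologically trivial.

\begin{theorem}\label{thm:inj}
Let $X$ be a smooth projective variety over~$\bbC$. For every~$i$, the image of the homomorphism
\[
\CH_i(X)\tto\Griff_{i+1}(X_{\Kbar}\times Y_{\Kbar})\, ,\qquad z\longmapsto z\times t\, ,
\]
is killed by~$2m^2$, and its kernel is contained in $m\cdot\CH_i(X)+\CH_i(X)_\tors$.
\end{theorem}

\begin{proof}
The first assertion is part of Lemma~\ref{lem:t}. If $z$ is in the kernel, Propositions \ref{prop:criterion} and~\ref{prop:pairing} give $z\otimes\frac1m=0$ in $\CH_i(X)\otimes\QZ$. This means that $z$ is divisible by~$m$ modulo torsion.
\end{proof}

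\subsection{}\label{subsec:summand}
To pass from $Y$ to an abelian variety, note that $h_1(C)$ is a direct summand of~$M(J_C)$, with integral coefficients. Indeed, an Abel--Jacobi embedding gives a morphism $M(C)\to M(J_C)$, a Poincar\'e divisor on $J_C\times C$ gives a morphism in the other direction, and the composition induces $\pm\id$ on~$h_1(C)$. As $\dim J_C=m+1$, it follows by duality that $h_1(C)\{m\}$ is a direct summand of $M(J_C)$ as well. Hence both $\fh$ and $\fh\{m\}$ are direct summands of the motive of the abelian variety
\[
A_Y=E'\times J_C\times F\, ,
\]
which has dimension $m+3$.

The field~$\Kbar$ is abstractly isomorphic to~$\bbC$, and Griffiths groups are defined algebraically. We may therefore regard varieties over~$\Kbar$ as complex varieties.

\begin{theorem}\label{thm:main}
Let $m\geq2$ be an integer.
\begin{enumerate}
\item\label{main1} There is a complex sixfold~$V$, the product of an abelian threefold and three curves, such that $\Griff^4(V)$ contains $(\bbZ/m\bbZ)^{\oplus\bbN}$.
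\item\label{main2} There is a complex abelian variety~$A$ of dimension $m+6$ such that $\Griff^4(A)$ and $\Griff_2(A)$ both contain $(\bbZ/m\bbZ)^{\oplus\bbN}$.
\item\label{main3} For every $g\geq2m+5$ there is a complex abelian variety~$A'$ of dimension~$g$ such that $\Griff^i(A')$ contains $(\bbZ/m\bbZ)^{\oplus\bbN}$ for all~$i$ with $4\leq i\leq g-2$.
\end{enumerate}
\end{theorem}

\begin{proof}
\ref{main1} Let $X$ be a very general principally polarized abelian threefold over~$\bbC$. Totaro~\cite{TotaroInf}, building on work of Nori~\cite{Nori}, Bloch and Esnault~\cite{BE}, and Rosenschon and Srinivas~\cite{RS}, proved that $\CH_1(X)/\ell$ is infinite for every prime~$\ell$. By Merkurjev and Suslin~\cite{MS}, the $\ell$-torsion subgroup of $\CH_1(X)=\CH^2(X)$ is finite, and hence so is $\CH_1(X)_\tors/\ell$. So if $Z=\CH_1(X)/\CH_1(X)_\tors$, then $Z/\ell Z$ is infinite for all~$\ell$.

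Let $V=X_{\Kbar}\times Y_{\Kbar}$, and let $U\subset\Griff_2(V)=\Griff^4(V)$ be the group of all classes $z\times t$ with $z\in\CH_1(X)$. By Theorem~\ref{thm:inj}, $U$ has finite exponent and maps onto $Z/mZ$. Having finite exponent, it is a direct sum of cyclic groups. Let $\ell^a>1$ be a prime power that exactly divides~$m$, and let $U_\ell$ be the $\ell$-primary part of~$U$. Then $\ell^{a-1}U_\ell$ maps onto $\ell^{a-1}Z/\ell^aZ\cong Z/\ell Z$, which is infinite. So infinitely many cyclic summands of~$U_\ell$ have order at least~$\ell^a$. As this holds for every prime dividing~$m$, the assertion follows.

\ref{main2} The classes in~$U$ come from the summand $M(X)\otimes\fh$ of~$M(V)$, and correspondences preserve algebraic and homological equivalence. Let $A=X_{\Kbar}\times A_{Y,\Kbar}$. By~\ref{subsec:summand}, the group~$U$ embeds into $\Griff_2(A)$ and into $\Griff_{m+2}(A)=\Griff^4(A)$.

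\ref{main3} Let $A'$ be the product of~$A$ with $r=g-m-6$ elliptic curves. For $0\leq j\leq r$ the group $\Griff^{i-j}(A)$ is a direct summand of $\Griff^i(A')$. By~\ref{main2}, the conclusion therefore holds for $4\leq i\leq r+4$ and for $m+4\leq i\leq g-2$. Since $r\geq m-1$, these two ranges cover all~$i$ with $4\leq i\leq g-2$.
\end{proof}

In codimension~$2$, Theorem~\ref{thm:inj} still produces torsion classes of every order.

\begin{corollary}
For every $m\geq2$ there are a product of three complex curves, and a complex abelian variety of dimension $m+3$, for which $\Griff^2$ has an element of order~$m$.
\end{corollary}

\begin{proof}
Take for $X$ a point in Theorem~\ref{thm:inj}. It follows that the order of~$t$ in $\Griff^2(Y_{\Kbar})$ is finite and divisible by~$m$. For the abelian variety, use the summand $\fh\{m\}$ of~$M(A_Y)$.
\end{proof}

\begin{remark}
The passage from $\Kbar$ to~$\bbC$ can be made concrete. Let $k\subset\bbC$ be a countable algebraically closed field over which the threefold~$X$ is defined. For any $s_0\in\bbC\setminus k$ there is a $k$-isomorphism $\Kbar\cong\bbC$ that sends $s$ to~$s_0$. So in Theorem~\ref{thm:main}\ref{main2} we may take $A=X\times E'\times J_C\times F$, where the curves are obtained from~\eqref{eq:C0} with $s=s_0$ and from a suitable cyclic isogeny $E'\to E$ of degree~$m$. We do not know whether abelian varieties give examples in codimension~$3$, or examples whose dimension is independent of~$m$.
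\end{remark}

\end{document}
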